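\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{Algebraic hyperbolicity of linear systems on arbitrary projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32Q45, 14J70, 14C20}
\keywords{algebraic hyperbolicity, hyperplane section, adjoint linear system, bend-and-break}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{construction}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\bP}{\mathbf P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
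\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\begin{abstract}
Let $X\subset\PP^N$ be any complex projective variety of dimension $n\ge2$, and suppose that no curve on $X$ lies in a linear space of dimension $50n$. We prove that a very general hyperplane section of $X$ and its complement are algebraically hyperbolic, and that all their subvarieties are of (log) general type. The linear order of the bound is optimal. We also give an asymptotically sharp bound for the codimension of the set of non-hyperbolic sections. As a corollary, the conjecture of Moraga and Yeong holds for every smooth projective variety and every ample line bundle, with $100n$ in place of $3n+1$.
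\end{abstract}

\maketitle

\section{Introduction}

All varieties in this paper are complex. Following Demailly \cite{Dem}, a projective variety with an ample line bundle $L$ is \emph{algebraically hyperbolic} if there is $\epsilon>0$ such that every curve $\Gamma$ on it, of geometric genus $g$, satisfies $2g-2\ge\epsilon\,L\cdot\Gamma$. A companion condition, due to Lang, asks that all subvarieties be of general type. Both are expected to be equivalent to Kobayashi hyperbolicity.

How positive must a linear system on a variety $X$ be for its very general member to be hyperbolic? For multiples of a very ample line bundle, the variational method of Clemens \cite{Cle}, Ein \cite{Ein88,Ein91} and Voisin \cite{Voi} gives bounds linear in $\dim X$. Coskun and Riedl \cite{CR19,CR23} refined the method for varieties with a dense group orbit. Recent work on projective and homogeneous spaces includes \cite{CRY,LZ,KS26}, and Kobayashi hyperbolicity is studied in \cite{Bro,GHX}. For line bundles that are merely ample, Moraga and Yeong proposed the following.

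\begin{conj}[\cite{MY}]\label{conj}
If $A$ is an ample line bundle on a smooth projective variety $X$ of dimension $n\ge 2$, then a very general member of $|K_X+mA|$ is algebraically hyperbolic whenever $m\ge3n+1$.
\end{conj}

They proved it for toric varieties, and Kwon and Seo \cite{KS25} proved it for spherical varieties with smooth orbit closures. Varieties with positive tangent bundle are treated in \cite{IMRY}. These arguments rest on the positivity of a twisted kernel bundle, which is obtained from the special geometry of $X$.

We show that neither a group action nor a factorization of the line bundle is needed. It is enough to look at the linear spans of curves. Let $X$ be a projective variety of dimension $n\geq2$, with arbitrary singularities. Let $L$ be a line bundle on $X$, and $V\subset H^0(X,L)$ a base point free subspace. The \emph{span} of a curve $\Gamma\subset X$ is $\dim V|_\Gamma-1$, the dimension of the linear space spanned by its image under $|V|$. Put
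\[
X_\ell:=\text{the union of all curves on $X$ of span at most $\ell$}.
\]
This is a closed subset (Lemma \ref{lem:scroll}).

Given $S\in|V|$ and a subvariety $Y\subset X$, a \emph{log model} $(\widetilde Y,\Delta)$ consists of a resolution $\widetilde Y\to Y$ and a simple normal crossing divisor $\Delta$. Here $\Delta=0$ if $Y\subset S$, and $\Delta$ is the reduced preimage of $S$ otherwise. We call $(X,S)$ \emph{$\epsilon$-hyperbolic modulo $X_\ell$} if
\[
K_{\widetilde Y}+\Delta-\epsilon L\quad\text{is pseudoeffective}
\]
for the log models of all positive-dimensional subvarieties $Y\not\subset X_\ell$. For curves this is Demailly's inequality on $S$, together with its logarithmic version on $X\setminus S$. Since $L$ is big on every such $Y$, it also makes $K_{\widetilde Y}+\Delta$ big.

The main result is the following.

\begin{thm}\label{thm:main}
There is $\epsilon>0$ such that $(X,S)$ is $\epsilon$-hyperbolic modulo $X_{50n}$ for very general $S\in|V|$.

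In particular, suppose that every curve on $X$ has span greater than $50n$. Then $S$ and $X\setminus S$ are algebraically hyperbolic, all subvarieties of $S$ are of general type, and all subvarieties of $X\setminus S$ are of log general type.
\end{thm}

The bound is optimal up to the constant. For $(\PP^n,\cO(2n))$ every curve has span at least $2n$, and yet a general member meets some line in at most two points \cite{Zai}.

The hypothesis on curves holds as soon as $V$ separates $50n+2$ points. It therefore holds for $(50n+1)$-very ample line bundles, and for products of $50n+1$ ample and globally generated line bundles. With Han's recent work on Fujita's conjecture \cite{Han}, it can also be checked for adjoint bundles.

\begin{coro}\label{cor:adjoint}
Let $X$ be a smooth projective variety of dimension $n\ge2$, let $A$ be any ample line bundle, and let $m\ge100n$. Then a very general $S\in|K_X+mA|$ and its complement are algebraically hyperbolic, and all their subvarieties are of general type and of log general type, respectively.
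\end{coro}

Thus Conjecture \ref{conj} is true for all $(X,A)$ up to an absolute constant. We do not reach the bound $3n+1$, and we prove nothing about transcendental entire curves.

Theorem \ref{thm:main} is a case of a stronger statement, which also measures the set of exceptional members.

\begin{thm}\label{thm:codim}
Let $e\ge0$ and $\kappa\ge5$ be integers, and let $\lambda<1$ satisfy $\lambda\log\frac{\kappa+1}2>1$. Let $\ell$ be an integer with
\[
\ell\ \ge\ \frac{n-1+e}{1-\lambda}+(\kappa^2+\kappa-1)(n+1).
\]
Then there is $\epsilon>0$ such that $(X,S)$ is $\epsilon$-hyperbolic modulo $X_\ell$ for all $S$ outside a countable union of closed subsets of codimension greater than $e$ in $|V|$.
\end{thm}

Taking $(e,\kappa,\lambda)=(0,5,\frac{11}{12})$ gives Theorem \ref{thm:main}, because $41n+17\le50n$. Taking $\kappa$ large shows that for each $\delta>0$ there is a constant $c_\delta$ with the following property: if $X_\ell=\emptyset$, then the non-hyperbolic members have codimension at least $(1-\delta)\ell-c_\delta n$. The leading coefficient $1$ is sharp. Indeed, for $(\PP^n,\cO(\ell+1))$ we have $X_\ell=\emptyset$, and the members containing a fixed line have codimension $\ell+2$.

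Let us describe the proof. The variational method places a curve that violates hyperbolicity on a scroll of small rank and controlled degree; compare \cite{CR19} and \cite[\S2.1]{GHX}. The usual next step is a sharp lower bound for the degree of that scroll, and we have no such bound in our generality. Instead we deform the curve together with a scroll, and break off a rational curve. A rational curve on a scroll of small rank and degree has small span, which gives the contradiction.

The difficulty is that carrying a scroll along may obstruct too many deformations. We therefore carry along single general directions in the Harder--Narasimhan filtration of the dual kernel bundle, and recover a scroll as a tangent space (Proposition \ref{prop:step}). A convexity argument shows that a usable scroll appears while the rank is still $O(n)$ (Proposition \ref{prop:stop}).

In Section \ref{sec:curves} we collect the tools on curves, including a relative form of bend-and-break. Theorem \ref{thm:codim} is proved in Section \ref{sec:hyp}, and Corollary \ref{cor:adjoint} in Section \ref{sec:adjoint}.

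\subsection*{Conventions}
Varieties and curves are integral. We write $\bP(G)$ for the bundle of \emph{lines} in a vector bundle $G$, and $\mu_{\min},\mu_{\max}$ for the extreme Harder--Narasimhan slopes. Pullbacks are often omitted from the notation. We put $\dim V=N+1$ and
\[
M:=\ker(V\otimes\cO_X\to L),\qquad E:=M^\vee=(V^\vee\otimes\cO_X)/L^{-1}.
\]
We assume $\ell<N$, since otherwise $X_\ell=X$ and there is nothing to prove.

\section{Curves and scrolls}\label{sec:curves}

\subsection{Preliminaries}

\begin{defn}
A \emph{scroll} along a morphism $W\to X$ is a subbundle $\Sigma\subset V^\vee\otimes\cO_W$ containing the pullback of $L^{-1}$.
\end{defn}

Note that $\Sigma^\vee$ is globally generated.

\begin{lemma}\label{lem:scroll}
The set $X_\ell$ is closed, and there is $\epsilon_0>0$ such that the following holds. Let $x:C\to X$ be a nonconstant morphism from a smooth projective curve, and $\Sigma$ a scroll along $x$.
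\begin{enumerate}
\item If $x(C)\not\subset X_\ell$ and $\rk\Sigma\le\ell+1$, then $\deg\Sigma^\vee\ge\epsilon_0\deg x^*L$.
\item If $C=\PP^1$, then $x(C)$ has span at most $\rk\Sigma-1+\deg\Sigma^\vee$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $r\le\ell+1$, let $I_r\subset X\times\mathrm{Gr}(r,V^\vee)$ be the variety of pairs $(y,\Pi)$ with $L^{-1}_y\subset\Pi$, and let $g$ be its second projection. The points of $I_{\ell+1}$ that are not isolated in their $g$-fiber form a closed set. Its image in $X$ is $X_\ell$, which is therefore closed.

If $y\notin X_\ell$, then each $(y,\Pi)\in I_r$ is isolated in its fiber. The first map of the Stein factorization of $g$ is then an isomorphism near $(y,\Pi)$, so $g^*g_*L^{-1}\to L^{-1}$ is surjective there. Choose $a>0$ such that $g_*L^{-1}\otimes\cO(a)$ is globally generated for all $r\le\ell+1$. Then $g^*\cO(a)\otimes L^{-1}$ has no base point over $X\setminus X_\ell$. This gives (1) with $\epsilon_0=1/a$.

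For (2), the map $V\to H^0(x^*L)$ factors through $H^0(\Sigma^\vee)$, which has dimension $\rk\Sigma+\deg\Sigma^\vee$.
\end{proof}

The next lemma lets us test a subvariety of any dimension on complete intersection curves.

\begin{lemma}\label{lem:test}
Let $(Y,\Delta)$ be a projective simple normal crossing pair of dimension $d$. Let $L$ be big and globally generated, with $L-\Delta$ effective. Suppose that $K_Y+\Delta-\epsilon L$ is not pseudoeffective, where $\epsilon\in(0,1)$ is rational.

Then an open subset $Y^\circ\subset Y$ is isomorphic to the complement of a closed set of codimension $\ge2$ in a normal projective variety $Y'$, and $Y'$ has a polarization whose general complete intersection curves $C\subset Y^\circ$ satisfy
\[
(K_Y+\Delta)\cdot C\le(d+1)\epsilon\,L\cdot C.
\]
\end{lemma}

\begin{proof}
Put $B=K_Y+(1-\epsilon)\Delta$. The least $t_0$ for which $B+t_0L$ is pseudoeffective satisfies $t_0>-\epsilon$. Choose a rational $t$ with $\max(t_0,0)<t<t_0+\epsilon$. Then $P=B+tL$ is big and $\QQ$-linearly equivalent to a klt log canonical divisor, while $P-\epsilon L$ is not big.

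By \cite{BCHM}, $P$ has a log canonical model $Y\dashrightarrow Y'$. This is a birational contraction, the pushforward $P'$ is ample, and $P\ge P'$ on a common resolution. So $P'-\epsilon L$ is not big there, and Siu's inequality \cite[Theorem 2.2.15]{Laz} gives $P'^d\le d\epsilon\,P'^{d-1}\cdot L$. Hence $P\cdot C\le d\epsilon\,L\cdot C$ for general complete intersections $C$ of multiples of $P'$. Finally, $\Delta\cdot C\le L\cdot C$.
\end{proof}

\subsection{Characteristic \texorpdfstring{$p$}{p} method: relative bend-and-break}

Let $\pi:W\to Z$ be a morphism of smooth projective varieties, and $f:C\to W$ a morphism from a smooth projective curve. Put $\cV=\ker(f^*T_W\to f^*\pi^*T_Z)$ and
\[
h(f):=\min\{\deg(f^*T_W/F): F\subset\cV\text{ a subbundle}\}.
\]
Equivalently, $h(f)=\deg f^*T_W-\deg^+\cV$, where $\deg^+$ denotes the sum of the positive Harder--Narasimhan slopes, counted with multiplicity.

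The following is a relative version of the theorem of Miyaoka and Mori \cite{MM}. The idea of breaking off many curves at once, at the price of one parameter each, is due to Jovinelly, Lehmann and Riedl \cite{JLR}.

\begin{prop}\label{prop:bb}
Suppose that $h(f)>0$ and $\dim Z\le n$. Let $Q$ be a nef line bundle on $W$, and $C^\circ\subset C$ a dense open subset. Then there is $r:\PP^1\to W$ such that $\pi r$ is nonconstant, $\pi r(0)\in\pi f(C^\circ)$, and
\[
\deg r^*Q\le(n+1)\frac{\deg f^*Q}{h(f)}.
\]
\end{prop}

\begin{proof}
Let $A$ be the sum of $Q$ and a small ample $\QQ$-divisor, and let $h'$ be slightly less than $h(f)$. Since $\deg r^*Q$ is an integer, it suffices to find $r$ with $\deg r^*A\le(n+1)\deg f^*A/h'$.

Spread out the data over a finitely generated ring. The pairs $(r,c)$ with $c\in C^\circ$, $\pi r(0)=\pi f(c)$, $\pi r$ nonconstant and $\deg r^*A$ so bounded form a scheme of finite type. It therefore suffices to find one over each general closed point of the base.

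Let $G$ be a Harder--Narasimhan factor of $\cV$, of slope $\mu$, and let $\delta>0$ be rational. The twist $G^\vee\langle\mu+\delta\rangle$ is ample \cite[\S6.4]{Laz}, and it stays ample in a general reduction. After pulling back by a Frobenius morphism of degree $q$, all line subbundles of $G$ thus have degree less than $q(\mu+\delta)$. Hence the pullback of $\cV$ has
\[
h^0\le q(\deg^+\cV+\delta\rk\cV)+O(1).
\]
Fix $\delta$ with $\delta\rk\cV<h(f)-h'$.

Let $f_q:C'\to W$ be the composite of $f$ with this Frobenius morphism. Choose $B=\lceil qh'/(n+1)\rceil$ distinct points $c_l\in C'$ over $C^\circ$, and put $z_l=\pi f_q(c_l)$. The scheme of maps $f':C'\to W$ with $\pi f'(c_l)=z_l$ for all $l$ has a component $\cM$ through $f_q$ of dimension at least $q\deg f^*T_W-nB-O(1)$. The fiber of $\cM\to\Hom(C',Z)$ has dimension at most $h^0$ at $f_q$. So for $q\gg0$ the image of $\cM$ in $\Hom(C',Z)$ has dimension at least $B$.

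Embed $Z$ in a projective space. On a positive-dimensional family of maps $C'\to Z$, evaluation at a general point $c'$ is nonconstant. Requiring the value at $c'$ to lie on a general hyperplane thus gives a nonempty subfamily of codimension one. Repeating this $B$ times, we find that for a dense set of tuples $(c'_l,H_l)_{l\le B}$ some $f'\in\cM$ satisfies $\pi f'(c'_l)\in H_l$ for all $l$.

Consequently there is a smooth pointed curve $(T,0)$ and a family of such solutions over $T\setminus\{0\}$ in which, for every $l$, the point $c'_l$ tends to $c_l$ and $H_l$ tends to a hyperplane missing $z_l$. Resolve the map $C'\times T\dashrightarrow W$ by point blow-ups. The preimage of $(c_l,0)$ is connected, and its image in $Z$ contains both $z_l$ and a point of the limit hyperplane. So it contains a rational curve whose image in $Z$ is a curve through $z_l$.

These $B$ rational curves lie in the fiber over $0$, whose total $A$-degree is $q\deg f^*A$. One of them has degree at most $q\deg f^*A/B$, as required.
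\end{proof}

\subsection{Lifting curves to projective bundles}

Let $k\subset\CC$ be a countable algebraically closed field, and $\cY$ a smooth variety defined over $k$.

\begin{defn}
A morphism $C\to\cY$ from a smooth projective complex curve is \emph{generic} if its image lies in no proper closed subset defined over $k$, and misses all such subsets of codimension $\ge2$.
\end{defn}

\begin{lemma}\label{lem:lift}
Let $C\to\cY$ be generic, and let $G$ be a vector bundle on $\cY$ defined over $k$. Put $\nu=\mu_{\min}(G|_C)$, and let $\nu'<\nu$. Then there are a finite cover $C'\to C$, of some degree $d$, and a line subbundle $\eta\subset G|_{C'}$ such that $d\nu'\le\deg\eta\le d\nu$ and the induced map $C'\to\bP(G)$ is generic.
\end{lemma}

\begin{proof}
We may assume $r=\rk G\ge2$. After a finite cover, which multiplies all slopes by its degree, we may also assume $\nu-\nu'\ge r-1$.

Let $B\subset\bP(G)$ be closed and defined over $k$. If $B$ is a proper subset, then so is $B|_C$. If $B$ has codimension $\geq2$, then so does $B|_C$. Indeed, $B$ contains whole fibers only over a set of codimension $\ge2$, and divisors of fibers only over a proper closed set.

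Start with $G'=G|_C$. As long as $\mu_{\max}(G')\ge\nu+1$, replace $G'$ by the kernel of a map $G'\to\CC_y$ that is nonzero on the maximal destabilizing subbundle $G_1$. Here $y$ is a new very general point at each step. The kernel is an extension of $G'/G_1$ by a subsheaf of $G_1$ containing $G_1(-y)$, so the inequality $\mu_{\min}\ge\nu$ persists. The degree drops at each step, so we arrive at $G'$ with all slopes in $[\nu,\nu+1)$.

Let $\xi$ be the dual tautological class on $\bP(G')$, and $F$ the class of a fiber. Then $\xi+(\nu+1)F$ is ample. Let $C'$ be a very general complete intersection of $r-1$ multiples of it. The tautological bundle $\eta$ on $C'$ satisfies
\[
\frac{\deg\eta}{\deg(C'/C)}=\deg G'-(r-1)(\nu+1)\ge\nu-(r-1)\ge\nu'.
\]

The map $\bP(G')\dashrightarrow\bP(G|_C)$ is undefined at only finitely many points, and it sends each modified fiber onto a hyperplane in a very general fiber. So the preimages of the countably many sets $B|_C$ of codimension $\ge2$ still have codimension $\geq2$. It follows that $\eta$ is a subbundle of $G|_{C'}$ and that $C'\to\bP(G)$ is generic.

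Finally, $\eta$ maps nontrivially to the last Harder--Narasimhan factor of $G|_{C'}$. This gives the upper bound.
\end{proof}

\section{Hyperbolicity of very general members}\label{sec:hyp}

\subsection{Setup}

Fix $e,\kappa,\lambda,\ell$ as in Theorem \ref{thm:codim} and $\epsilon_0$ as in Lemma \ref{lem:scroll}. Put
\[
\beta=(\kappa^2+\kappa-1)(n+1),\qquad \epsilon=\frac{\epsilon_0}{(n+1)(\beta+2)}.
\]
Let $k_0\subset\CC$ be a countable algebraically closed field of definition of $(X,L,V)$. Let $S\in|V|$ lie in no closed subset of codimension greater than $e$ defined over $k_0$. We shall prove that $(X,S)$ is $\epsilon$-hyperbolic modulo $X_\ell$.

Suppose not. Let $x:(Y,\Delta)\to X$ be a log model with $x(Y)\not\subset X_\ell$ such that $K_Y+\Delta-\epsilon L$ is not pseudoeffective. Apply Lemma \ref{lem:test}. The Harder--Narasimhan filtration of $E|_{Y^\circ}$ for the polarization of $Y'$ extends to a filtration of $x^*E$ by saturated subsheaves. By \cite{MR,Fle}, it restricts to the Harder--Narasimhan filtration on general complete intersection curves of large degree.

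\begin{construction}\label{con:family}
The data $Y,\Delta,x$ and the filtration are defined over a finitely generated extension $K$ of $k_0(S)$. Adjoin to $k_0$ a transcendence basis of $K/k_0(S)$, and let $k\subset\CC$ be the algebraic closure of the result. Then $Kk$ is finite over $k(S)$, which has transcendence degree at least $N-e$ over $k$. Spreading out over a model of $Kk$ gives the following objects over $k$:
\begin{itemize}
\item a smooth variety $U$ with $\dim U\ge N-e$, and a morphism $s:U\to V\setminus\{0\}$ such that $U\to|V|$ is unramified;
\item a smooth projective family $\cY\to U$ with a relative simple normal crossing divisor $\Delta$;
\item a morphism $x:\cY\to X$ and a filtration of $x^*E$ by saturated subsheaves.
\end{itemize}
The original data form the fiber over a point of $U(\CC)$ that is generic over $k$. Evaluating $s$ along $x$ gives a section $\sigma$ of $x^*L$. Either $\sigma=0$, or its zero set is $\Delta$.

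Let $Z$ be a resolution, over $k$, of the closure of $x(\cY)$. Remove from $\cY$ a closed subset of codimension $\ge2$, so that $x$ lifts to $\cY\to Z$ and the filtration consists of subbundles. A very general complete intersection curve $C_0\subset Y^\circ$ of large degree is generic in $\cY$. (If $\dim Y=1$, then $C_0=Y$.)
\end{construction}

\begin{notation}
On $C_0$ and its finite covers, we divide all degrees by the degree of $L$. They are then invariant under covers. With this convention, Lemma \ref{lem:test} gives
\begin{equation}\label{eq:chi}
\chi:=\deg(K_Y+\Delta)|_{C_0}\le\frac{\epsilon_0}{\beta+2}.
\end{equation}
Let $\mu_1\ge\dots\ge\mu_N\ge0$ be the slopes of $E|_{C_0}$, with multiplicity. Their sum is $1$. For a slope $\nu$, let $E_\nu$ be the step of the filtration on $\cY$ that collects the slopes $\ge\nu$. Define
\[
\phi(\rho)=\sum_{l>\rho}\mu_l\qquad(\rho=0,\dots,N),
\]
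and interpolate linearly. Then $\phi:[0,N]\to[0,1]$ is convex and nonincreasing, with $\phi(0)=1$ and $\phi(N)=0$.
\end{notation}

If a subsheaf of $M$ on a cover of $C_0$ has corank $R$ and degree $-D$, then
\begin{equation}\label{eq:lower}
D\ge\phi(R),\qquad\text{and}\qquad D\ge\epsilon_0\ \text{ if }R\le\ell.
\end{equation}
The first inequality holds because $M$ has slopes $-\mu_l$. The second is Lemma \ref{lem:scroll}(1), applied to the annihilator of the subsheaf.

Put $\cT_0=T_\cY(-\log\Delta)|_{C_0}$ and $\cK_0=\ker(\cT_0\to T_Z|_{C_0})$. Since $\cT_0$ is an extension of a trivial bundle by $T_Y(-\log\Delta)|_{C_0}$, it has degree $-\chi$. The next lemma is all that we need from the classical variational method.

\begin{lemma}\label{lem:var}
The sheaf $\cK_0$ embeds in $M|_{C_0}$ with corank $R_0\le n-1+e$.
\end{lemma}

\begin{proof}
Let $v$ be a local section of $\cK_0$, and write $\sigma$ in a frame of $L$ pulled back from $X$. Since $dx(v)=0$, the value of $ds(v)\in V$ at $x$ is $v(\sigma)$.

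Put $a(v)=0$ if $\sigma=0$, and $a(v)=v(\sigma)/\sigma$ otherwise. This function is independent of the frame, and it is regular because $v$ is logarithmic. So $v\mapsto ds(v)-a(v)s$ maps $\cK_0$ to $M$.

At a general point, a vector in the kernel of this map is tangent to $Y$, because $U\to|V|$ is unramified. It is then zero, because $Y$ is birational to its image in $X$. Finally, $\rk\cK_0=\dim U+\dim Y-\dim Z\ge N-e+1-n$.
\end{proof}

\subsection{Scrolls from destabilizing directions}

\begin{construction}
Let $\nu_1,\dots,\nu_i$ be positive slopes of $E|_{C_0}$, not necessarily distinct. Put $\cY_0=\cY$, $P_0=Z$, and
\[
\cY_l=\cY_{l-1}\times_\cY\bP(E_{\nu_l}),\qquad P_l=P_{l-1}\times_Z\bP(E|_Z).
\]
There are natural morphisms $g_l:\cY_l\to P_l$.

A finite cover $C\to C_0$ with line subbundles $\eta_l\subset E_{\nu_l}|_C$ defines a map $C\to\cY_i$. We call this map \emph{admissible} if it is generic and
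\begin{equation}\label{eq:adm}
\mu_{\max}\bigl((E/E_{\nu_l})|_C\bigr)\le\deg\eta_l\le\nu_l\qquad(1\le l\le i),
\end{equation}
where $\mu_{\max}(0)=0$. Let $\cT_l=T_{\cY_l}(-\log\Delta)|_C$, with $\Delta$ pulled back from $\cY$, and put
\[
\cK_l=\ker(\cT_l\to T_{P_l}|_C),\qquad R_l=N-\rk\cK_l,\qquad D_l=-\deg\cK_l .
\]
\end{construction}

\begin{prop}\label{prop:step}
Let $C\to\cY_i$ be admissible, with $i\ge1$. Then there are inclusions $\cK_i\subset\dots\subset\cK_0\subset M|_C$.

Put $\rho=\rk E_{\nu_i}$ and $j=R_i-R_{i-1}$. There are a smooth projective variety $W$ over $Z$, a scroll $\Sigma$ on $W$, and a lift $f:C\to W$ of $C\to Z$ such that
\begin{align}
\rk\Sigma&=1+\rho+j,\label{eq:rank}\\
\deg f^*\Sigma^\vee&\le\phi(\rho)-j\deg\eta_i+D_{i-1}-D_i,\label{eq:deg}\\
h(f)&\ge D_i-\chi.\label{eq:h}
\end{align}
\end{prop}

\begin{proof}
\emph{The inclusions.} Let $\cG_l=\ker(\cT_l\to T_{P_{l-1}}|_C)$ and $\cN_l=\eta_l^{-1}\otimes(E_{\nu_l}/\eta_l)$. Since $\cY_l\to\cY_{l-1}$ is a projective bundle, we have an exact sequence
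\[
0\to\cN_l\to\cG_l\to\cK_{l-1}\to0.
\]
The differential $dg_l$ maps $\cG_l$ to $T_{P_l/P_{l-1}}|_C=\eta_l^{-1}\otimes(E/\eta_l)$, with kernel $\cK_l$. On $\cN_l$ it is the natural inclusion. It therefore induces a map
\[
\theta_l:\cK_{l-1}\to\eta_l^{-1}\otimes(E/E_{\nu_l})
\]
whose kernel is identified with $\cK_l$. This gives the inclusions.

Let $\cI_l$ be the image of $\theta_l$. It has rank $R_l-R_{l-1}$ and degree $D_l-D_{l-1}$, and there is an exact sequence
\begin{equation}\label{eq:ext}
0\to\cN_l\to\cG_l/\cK_l\to\cI_l\to0.
\end{equation}
By \eqref{eq:adm}, every quotient of $\cN_l$ has degree $\ge0$, and every subsheaf of $\cI_l$ has degree $\le0$.

\emph{The scroll.} Let $Z_i\subset P_i$ be the closure of $g_i(\cY_i)$. At a general point of $Z_i$ with last coordinate $\eta\subset E$, write
\[
T_{Z_i}\cap T_{P_i/P_{i-1}}=\eta^{-1}\otimes(\overline\Sigma/\eta),\qquad\eta\subset\overline\Sigma\subset E.
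\]
Choose a resolution $W\to Z_i$, over $k$, on which $\overline\Sigma$ extends to a subbundle of $E$. Let $\Sigma$ be its preimage in $V^\vee\otimes\cO_W$. Since $C$ is generic, the rational map $\cY_i\dashrightarrow W$ is defined along $C$. This gives $f$.

By generic smoothness, $dg_i(\cG_i)=T_{Z_i}\cap T_{P_i/P_{i-1}}$ at a general point of $C$. Hence $f^*\overline\Sigma$ contains $E_{\nu_i}$, and $f^*\overline\Sigma/E_{\nu_i}$ is the saturation of $\eta_i\otimes\cI_i$. This proves \eqref{eq:rank}. It also gives
\[
\deg f^*\overline\Sigma\ge1-\phi(\rho)+j\deg\eta_i+D_i-D_{i-1}.
\]
Since $\deg f^*\Sigma^\vee=1-\deg f^*\overline\Sigma$, this is \eqref{eq:deg}.

\emph{The deformations.} The differential of $\cY_i\dashrightarrow W$ embeds $\cT_i/\cK_i$ in $f^*T_W$ as a subsheaf of full rank. Let $F\subset\ker(f^*T_W\to T_Z|_C)$ be a subbundle, and $F'$ its preimage in $\cT_i$. Then
\[
\cK_i\subset F'\subset\cG:=\ker(\cT_i\to T_Z|_C),
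\]
and
\[
\deg(f^*T_W/F)\ge\deg(\cT_i/\cG)+\deg(\cG/F').
\]
The first term on the right is $\deg(\cT_0/\cK_0)=D_0-\chi$.

The kernels of the maps $\cT_i\to T_{P_l}|_C$ filter $\cG/\cK_i$ with factors $\cG_l/\cK_l$. By \eqref{eq:ext}, the sheaf $\cG/F'$ is therefore filtered by quotients of the $\cN_l$ and of the $\cI_l$. These have degree at least $0$ and at least $\deg\cI_l$, respectively. Thus $\deg(\cG/F')\ge D_i-D_0$, and \eqref{eq:h} follows.
\end{proof}

We now choose the slopes $\nu_l$ so that the degree of the scroll is comparable to the number of deformations.

\begin{prop}\label{prop:stop}
There are a smooth projective variety $W$ over $Z$, a scroll $\Sigma$ on $W$, a lift $f:C\to W$ of a finite cover of $C_0$, and a number $D\ge\epsilon_0$ such that
\[
\rk\Sigma-1\le\frac{R_0}{1-\lambda},\qquad \deg f^*\Sigma^\vee\le(\kappa^2+\kappa-1)D,\qquad h(f)\ge D-\chi.
\]
\end{prop}

\begin{proof}
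By Lemma \ref{lem:var} we have $R_0/(1-\lambda)\le\ell$. In particular $D_0\ge\epsilon_0$, by \eqref{eq:lower}. If $\kappa D_0\ge1$, take $W=Z$, $\Sigma=L^{-1}$ and $D=D_0$. Then $h(f)=\deg T_Z|_{C_0}\ge\deg(\cT_0/\cK_0)=D_0-\chi$, as required. So assume $\kappa D_0<1$.

For $t\ge0$, let $b(t)=\min\{u:\phi(u)\le t\}$. This function is nonincreasing. Suppose that we have an admissible curve in $\cY_i$ with
\begin{equation}\label{eq:inv}
D_i\le\kappa^{-i}D_0,\qquad R_i\le R_0+\lambda\,b(\kappa D_i).
\end{equation}
For $i=0$, the curve $C_0$ qualifies.

Put $a=b(\kappa D_i)$ and $c=b(D_i)$. By \eqref{eq:lower} we have $a\le c\le R_i$. Together with \eqref{eq:inv}, this gives
\begin{equation}\label{eq:bound}
c\le R_i\le\frac{R_0}{1-\lambda},\qquad\text{and hence}\qquad D_i\ge\epsilon_0.
\end{equation}
Since $\phi(a)=\kappa D_i$ and $\phi(c)=D_i$, we have
\[
\int_a^c\frac{-\phi'(u)}{\phi(u)+D_i}\,du=\log\frac{\kappa+1}2>\frac1\lambda.
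\]
So there is a non-integer $u\in(a,c)$ at which the slope $\nu_{i+1}:=-\phi'(u)$ exceeds $\frac{\phi(u)+D_i}{\lambda(c-a)}$. By Lemma \ref{lem:lift}, a cover of our curve has an admissible lift to $\cY_{i+1}$ with
\begin{equation}\label{eq:eta}
\deg\eta_{i+1}\ge\frac{\phi(u)+D_i}{\lambda(c-a)}.
\end{equation}

Apply Proposition \ref{prop:step} to this lift. We have $\rho\ge u$ and $\phi(\rho)=\phi(u)-(\rho-u)\nu_{i+1}$. Since $\deg\eta_{i+1}\le\nu_{i+1}$, inequality \eqref{eq:deg} yields
\begin{equation}\label{eq:key}
0\le\deg f^*\Sigma^\vee\le\phi(u)+D_i-D_{i+1}-(\rho+j-u)\deg\eta_{i+1}.
\end{equation}
Now \eqref{eq:eta} and $D_{i+1}\ge0$ give $j\le\rho+j-u\le\lambda(c-a)$. As $u\le R_i$, we conclude that
\begin{equation}\label{eq:new}
\max(R_{i+1},\,\rho+j)\le R_i+\lambda(c-a)\le R_0+\lambda c\le\frac{R_0}{1-\lambda}.
\end{equation}
In particular $D_{i+1}\ge\epsilon_0$. There are two cases.
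\begin{itemize}
\item Suppose $D_{i+1}\ge D_i/\kappa$. Then \eqref{eq:key} gives
\[
\deg f^*\Sigma^\vee\le(\kappa+1)D_i-D_{i+1}\le(\kappa^2+\kappa-1)D_{i+1}.
\]
So the proposition holds with $D=D_{i+1}$.
\item Suppose $D_{i+1}<D_i/\kappa$. Then $c\le b(\kappa D_{i+1})$. By \eqref{eq:new}, condition \eqref{eq:inv} holds for $i+1$, and we repeat the step.
\end{itemize}
The second case occurs only finitely often, because $\epsilon_0\le D_i\le\kappa^{-i}D_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:codim}}

\begin{proof}
Take $W,\Sigma,f,D$ from Proposition \ref{prop:stop}. By \eqref{eq:chi} and $D\ge\epsilon_0$, we have $h(f)\ge\frac{\beta+1}{\beta+2}D>0$. Hence
\[
(n+1)\frac{\deg f^*\Sigma^\vee}{h(f)}\le\frac{\beta(\beta+2)}{\beta+1}<\beta+1.
\]
This ratio is unaffected by our normalization of degrees.

Let $C^\circ\subset C$ be the set of points that map outside $X_\ell$ and into the locus where $Z$ is isomorphic to its image in $X$. It is open, and it is nonempty because $C_0$ is generic. Apply Proposition \ref{prop:bb} with $Q=\det\Sigma^\vee$. We obtain $r:\PP^1\to W$ such that $r^*\Sigma^\vee$ has ordinary degree at most $\beta$, and the image of $r$ in $X$ is a curve $\Gamma\not\subset X_\ell$.

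By Lemmas \ref{lem:scroll}(2) and \ref{lem:var}, the span of $\Gamma$ is at most
\[
\frac{n-1+e}{1-\lambda}+\beta\le\ell.
\]
So $\Gamma\subset X_\ell$, which is a contradiction.
\end{proof}

\begin{rmk}
If $X$ contains no rational curve, then the conclusion of Theorem \ref{thm:codim} already holds for $\ell=n-1+e$. Indeed, Lemma \ref{lem:var} and \eqref{eq:lower} still give $D_0\ge\epsilon_0$, while Proposition \ref{prop:bb} with $W=Z$ forces $\chi\ge D_0$.
\end{rmk}

\section{Adjoint linear systems}\label{sec:adjoint}

In this section $X$ is smooth and $A$ is ample. To apply Theorem \ref{thm:main}, we need $K_X+mA$ to separate $O(n)$ points with $m=O(n)$. This follows from the method of Angehrn--Siu \cite{AS} and Helmke \cite{Hel}, combined with a multiplicity estimate of Han. Han also applies his estimate to point separation in \cite{Han}. We derive the form we need and claim no novelty for this step.

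Let $(X,\Theta)$ be log canonical at a point $y$. Let $b_y(\Theta)$ be the log canonical threshold of the maximal ideal $\mathfrak m_y$ with respect to this pair. If the pair is klt at $y$, we regard $X$ as its minimal lc center at $y$.

\begin{thm}[{\cite[Theorem 1.4]{Han}}]\label{thm:han}
Suppose that the minimal lc center $F$ at $y$ has dimension $0<d<n$. Put $a=(d-b_y(\Theta))/2$, and let $c+d$ be the embedding dimension of $F$ at $y$. Then $0<b_y(\Theta)\le d$ and
\[
\mult_yF\le\frac{(a+c)^{a+c}}{a^ac^c},
\]
where the right side is $1$ if $ac=0$.
\end{thm}

Write $\mathrm e$ for Euler's number. Since $a+c\le n$ and $a\le d/2$, the right side is at most $(\mathrm en/a)^a\le(2\mathrm en/d)^{d/2}$. If $d=1$, then $F$ is smooth at $y$, because minimal lc centers are normal.

\begin{prop}\label{prop:sep}
Let $r\ge3n$. Put $\gamma_1=r$ and $\gamma_d=r^{1/d}\sqrt{2\mathrm en/d}$ for $d\ge2$. If $m>\gamma_1+\dots+\gamma_n$, then any $r$ distinct points impose independent conditions on $|K_X+mA|$.
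\end{prop}

\begin{proof}
The sequence $\gamma_d$ is decreasing, and $r\mult_yF\le\gamma_d^d$ for every $d$-dimensional minimal lc center $F$ at $y$. Let $\Xi$ be a nonempty set of at most $r$ points. By induction on $|\Xi|$, it suffices to find a section that is nonzero at exactly one point of $\Xi$.

We construct effective divisors $\Theta_i\sim_\QQ t_iA$, nested nonempty subsets $\Xi_i\subset\Xi$, and strictly decreasing subvarieties $F_i$ such that
\begin{itemize}
\item $(X,\Theta_i)$ is not log canonical at any point of $\Xi\setminus\Xi_i$;
\item $(X,\Theta_i)$ is log canonical at each point of $\Xi_i$, with minimal lc center $F_i$.
\end{itemize}
Start with $\Theta_0=0$, $\Xi_0=\Xi$ and $F_0=X$.

\emph{The inductive step.} Suppose $d_i=\dim F_i>0$. Choose a rational $\tau$ slightly less than $1/\gamma_{d_i}$. Since $A^{d_i}\cdot F_i\ge1$, a dimension count gives, for large and divisible $q$, a nonzero section of $qA|_{F_i}$ lying in $\mathfrak m_y^{q\tau}$ for all $y\in\Xi_i$. Lift it to a general section of $qA$ on $X$, and let $G$ be $1/q$ times its divisor. We claim that
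\begin{equation}\label{eq:deficit}
b_y(\Theta_i+tG)\le b_y(\Theta_i)-t\tau
\end{equation}
whenever $y\in\Xi_i$ and $(X,\Theta_i+tG)$ is log canonical at $y$.

For $i=0$, use the order of vanishing at $y$. For $i>0$, both $F_i$ and $\{y\}$ are lc centers of the pair $(X,\Theta_i+b_y(\Theta_i)\,\mathfrak m_y)$. By \cite[Theorem 4.40]{Kol}, on a dlt modification a stratum dominating $F_i$ contains a stratum mapping to $y$. Take a monomial valuation $v$ at the smaller stratum, with very large weights on the divisors that contain the larger one and weight $1$ on the others. Then $v$ is an lc place centered at $y$, and $v(I_{F_i})\ge q\tau\,v(\mathfrak m_y)$. Hence $v(G)\ge\tau\,v(\mathfrak m_y)$, which proves \eqref{eq:deficit}.

Let $t$ be the largest number for which $(X,\Theta_i+tG)$ is log canonical at some point of $\Xi_i$. By \eqref{eq:deficit}, $t\le n/\tau<q$. By Bertini's theorem, every new lc center through such a point lies in $F_i\cap\operatorname{Supp}G$. So the minimal lc centers at these points are strictly contained in $F_i$.

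Let $F_{i+1}$ be maximal among these centers, and let $\Xi_{i+1}$ be the set of points of $\Xi_i$ at which it is the minimal lc center. By maximality, none of the other centers meets $\Xi_{i+1}$. Add to $\Theta_i+tG$ a very small multiple of an effective divisor $\QQ$-linearly equivalent to $A$ that contains those other centers and misses $\Xi_{i+1}$. The result is $\Theta_{i+1}$.

\emph{The total coefficient.} The process ends with $F_l=\Xi_l=\{y\}$. Put $b_i=b_y(\Theta_i)$, so that $n=b_0\ge\dots\ge b_l=0$ and $b_i\le d_i$. By \eqref{eq:deficit}, up to an arbitrarily small error,
\[
t_l\le\sum_{i<l}(b_i-b_{i+1})\gamma_{d_i}\le\int_0^n\gamma_{\lceil u\rceil}\,du=\gamma_1+\dots+\gamma_n<m.
\]
Scale $\Theta_l$ down slightly, and add a small multiple of a general ample divisor with high multiplicity at $y$. Then $y$ is an isolated point of the non-klt locus, and this locus still contains $\Xi$. Nadel vanishing \cite[Theorem 9.4.8]{Laz} gives the required section.
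\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:adjoint}]
Take $r=51n$. Then $\gamma_1=51n$ and $\gamma_2=\sqrt{51\mathrm e}\,n<12n$. For $3\le d\le n$, Bernoulli's inequality gives $r^{1/d}\le1+\frac3dr^{1/3}$, and we have $r^{1/3}\le3.1\sqrt n$. Since $\sum_{d\le n}d^{-1/2}\le2\sqrt n$ and $\sum_{d\ge3}d^{-3/2}\le\sqrt2$, it follows that
\[
\sum_{d=3}^n\gamma_d\le\sqrt{2\mathrm e}\,\bigl(2+9.3\sqrt2\bigr)\,n<36n.
\]
So Proposition \ref{prop:sep} applies for $m\ge100n$.

Thus $|K_X+mA|$ is base point free, and every curve has span at least $51n-1>50n$. In particular $K_X+mA$ is ample and $X_{50n}=\emptyset$. Theorem \ref{thm:main} now gives the statement.
\end{proof}

\end{document}
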